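\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[textwidth=16cm,hmarginratio=1:1]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ri}{\mathring R}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}

\begin{document}

\title[Topological universality of open Richardson varieties]
{Topological Universality of Open Richardson Varieties and Extensions of Verma Modules}
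\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let \(G=\mathrm{SL}_N(\CC)\). For every finite simplicial complex \(K\), we construct an open Richardson variety, for a suitable \(N\), whose suspension has an iterated suspension of \(K\) as a homotopy retract. For large \(N\), every finite abelian group of order at most \(\exp(N^{1-\epsilon})\) is a direct summand of the integral cohomology of an open Richardson variety of \(G\), and torsion of order at least \(\exp\exp(N^c)\) occurs. Hence the extension groups between standard sheaves, the geometric form of Verma modules, depend on the characteristic for primes beyond every polynomial in \(N\). We also obtain an open Richardson variety that is not formal, and one that carries a nontrivial algebraic vector bundle. The varieties are built by prescribing the Lusztig cycles of a right inductive weave.
\end{abstract}

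\maketitle
\tableofcontents

\section{Introduction}

Let \(G=\mathrm{SL}_N(\CC)\), let \(B^+\) and \(B^-\) be opposite Borel subgroups, and identify the Weyl group with \(S_N\). For \(v\leq w\), the open Richardson variety
\[
 \Ri_{v,w}=(B^+wB^+\cap B^-vB^+)/B^+
\]
is smooth and affine of dimension \(\ell(v,w)=\ell(w)-\ell(v)\).

Its cohomology has a representation-theoretic meaning. Let \(\Bbbk\) be a field, let \(j_w\) be the inclusion of the Schubert cell of \(w\), and let \(\Delta_w=j_{w!}\Bbbk[\ell(w)]\) be the standard sheaf. Adjunction and the contraction of an opposite cell to its fixed point give
\begin{equation}\label{eq:ext}
 \Ext^i_{\Bbbk}(\Delta_v,\Delta_w)
 \cong H_c^{i+\ell(v,w)}(\Ri_{v,w};\Bbbk)
 \cong H_{\ell(v,w)-i}(\Ri_{v,w};\Bbbk);
\end{equation}
see \cite[Section~4]{RSW}. For \(\Bbbk=\CC\), these are the extension groups between Verma modules in a regular integral block of category \(\mathcal O\) \cite{BGS}.

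Describing these groups is a long-standing problem. The work of Gabber and Joseph \cite{GJ} suggested that their dimensions are, up to sign, the coefficients of the Kazhdan--Lusztig \(R\)-polynomials. This holds in degrees \(0\) and \(\ell(v,w)\) \cite{Car} and, by a recent theorem of Barkley, Gaetz, and Lam \cite{BGL}, in degree \(\ell(v,w)-1\). Boe \cite{Boe} showed that it fails in general, and further unexpected extensions were found by Ko and Mazorchuk \cite{KM}.

Open Richardson varieties are braid varieties, and so they carry cluster structures \cite{CGGLSS,GLSBS,GLSB}. Lam and Speyer \cite{LS1,LS2} studied the mixed Hodge theory of cluster varieties. In the acyclic case they expressed it through a spectral sequence built from independence complexes. Galashin and Lam \cite{GL} related the cohomology of \(\Ri_{v,w}\) to link homology. Several other invariants have recently turned out to be simple. The point count depends only on the Bruhat interval \cite{OAI}, and the integral Chow groups vanish in positive codimension \cite{Hl}. All algebraic vector bundles are trivial when the cluster type is finite with at most one component not of type \(A\) \cite{LL}.

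The results above on \eqref{eq:ext} concern characteristic zero. They leave the following problem open.

\begin{quote}
\emph{Which finite abelian groups occur in \(H^*(\Ri_{v,w};\ZZ)\)? Is there a polynomial \(f\) such that the dimensions in \eqref{eq:ext} are the same in characteristic \(0\) and in every characteristic \(p>f(N)\)?}
\end{quote}

The corresponding question for the stalks of intersection cohomology complexes was answered negatively by Williamson \cite{Wil}. His theorem concerns different groups, and we know of no earlier answer for \eqref{eq:ext}. We show that all finite abelian groups occur and that no such polynomial exists.

We use a matrix that appears in the work of Bi \cite{Bi} on the monoidal categorification of braid varieties. Bi records in a strictly upper-triangular matrix \(A_\beta\) the weight with which each Lusztig cycle of the right inductive weave enters each later trivalent vertex. The inverse of \(I-A_\beta\) gives the Lusztig parameters and the commutation matrix of the seed. The categorification is then proved by removing one letter at a time, the last column of \(A_\beta\) specifying which vertices become frozen. Here we add letters one at a time so as to prescribe \(A_\beta\), and with it the frozen set and the exchange matrix.

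\subsection{Main results}

For a finite simple graph \(\Gamma\) with vertex set \(V\), put
\[
 Z_\Gamma:=\{x\in\CC^V\mid (x_k,x_l)\neq(0,0)
 \text{ for every edge }\{k,l\}\}.
\]
This is the complement of an arrangement of coordinate subspaces.

\subsubsection{Retracts of open Richardson varieties}

\begin{theorem}[Theorem~\ref{thm:retract} and Corollary~\ref{cor:stable}]\label{thm:A}
Let \(\Gamma\) be a bipartite graph with parts of sizes \(m\) and \(n\) and edge set \(E\), and put \(N=6m+8n+8|E|\). There are \(v\leq w\) in \(S_N\) and a morphism \(\Ri_{v,w}\to Z_\Gamma\) that admits a continuous section.

Consequently, for every finite simplicial complex \(K\), some iterated suspension of \(K\) is a homotopy retract of the suspension of an open Richardson variety of type \(A\).
\end{theorem}

Thus, up to a shift, every finite stable homotopy type is a summand of an open Richardson variety.

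\subsubsection{Torsion and extension groups}

The bound on \(N\) is linear in the size of the graph. This leads to quantitative statements.

\begin{theorem}[Theorems~\ref{thm:torsion} and~\ref{thm:double}]\label{thm:B}
There is a constant \(c>0\) such that the following hold for every \(\epsilon>0\) and all sufficiently large \(N\).
\begin{enumerate}
\item Every finite abelian group of order at most \(\exp(N^{1-\epsilon})\) is a direct summand of \(H^*(\Ri_{v,w};\ZZ)\) for some \(v\leq w\) in \(S_N\).
\item For some \(v\leq w\) in \(S_N\), the group \(H^*(\Ri_{v,w};\ZZ)\) has an element of finite order at least \(\exp\exp(N^c)\).
\end{enumerate}
\end{theorem}

\begin{theorem}[Corollary~\ref{cor:ext}]\label{thm:C}
Let \(\epsilon>0\) and let \(N\) be sufficiently large. For every prime \(p\leq\exp(N^{1-\epsilon})\), there are \(v\leq w\) in \(S_N\) and \(i\geq0\) with
\[
 \dim\Ext^i_{\FF_p}(\Delta_v,\Delta_w)
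 >\dim\Ext^i_{\QQ}(\Delta_v,\Delta_w).
\]
\end{theorem}

\subsubsection{Massey products and vector bundles}

The retraction also transports unstable information. Part (2) below shows that the triviality theorem of \cite{LL} does not extend to all open Richardson varieties.

\begin{theorem}[Theorems~\ref{thm:massey} and~\ref{thm:bundle}]\label{thm:D}
\leavevmode
\begin{enumerate}
\item Some open Richardson variety of \(\mathrm{SL}_{82}\) is not rationally formal.
\item Some open Richardson variety of \(\mathrm{SL}_{44}\) carries an algebraic vector bundle of rank two that is stably trivial and topologically nontrivial.
\end{enumerate}
\end{theorem}

These theorems exhibit direct summands. They do not compute the full groups \eqref{eq:ext}, and we do not claim that the bounds are optimal.

The argument falls into a combinatorial part and a topological part. Section~\ref{sec:matrix} expresses the exchange matrix through \(I-A_\beta\) and gives a rule for \(A_\beta\) in type \(A\). Section~\ref{sec:words} uses this rule to identify certain Richardson varieties with explicit hypersurface complements. Such a complement maps to \(Z_\Gamma\). In Section~\ref{sec:retract} we double every vertex and place complex conjugate values on the two copies. All the defining equations then become negative, which produces a section. The applications are derived in Section~\ref{sec:applications}. Sections~\ref{sec:cluster} and~\ref{sec:braid} contain the background.

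\section{Cluster algebras}\label{sec:cluster}

A seed has a finite vertex set \(J=J_{\mathrm{ex}}\sqcup J_{\mathrm{fr}}\), variables \((x_k)_{k\in J}\), and integers \(\varepsilon_{kl}\) for \(k\in J_{\mathrm{ex}}\), \(l\in J\), skew-symmetric on \(J_{\mathrm{ex}}\). Its exchange relations are
\begin{equation}\label{eq:exchange}
 x_kx_k'=\prod_{l\in J}x_l^{[\varepsilon_{kl}]_+}
        +\prod_{l\in J}x_l^{[-\varepsilon_{kl}]_+}
 \qquad(k\in J_{\mathrm{ex}}).
\end{equation}
We write \(\mathcal A\) for its cluster algebra over \(\CC\), with the frozen variables inverted.

\begin{theorem}[{\cite[Corollary~1.21]{BFZ}}]\label{thm:BFZ}
If the quiver on \(J_{\mathrm{ex}}\) is acyclic, then \(\mathcal A\) is generated over the Laurent polynomial ring in the frozen variables by \(x_k,x_k'\) \((k\in J_{\mathrm{ex}})\), with defining relations \eqref{eq:exchange}.
\end{theorem}

For a graph \(\Gamma\) with vertex set \(V\), write \(k\sim l\) for adjacency, and set
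\begin{equation}\label{eq:Y}
 P_k:=x_kx_k'-\prod_{l\sim k}x_l,\qquad
 Y_\Gamma:=\{(x,x')\in\CC^V\times\CC^V\mid P_k\neq0\text{ for all }k\}.
\end{equation}

\begin{lemma}\label{lem:model}
Let \(\Gamma\) be a bipartite graph on \(J_{\mathrm{ex}}\). Suppose that \(\varepsilon_{ij}=1\) whenever \(i\sim j\) and \(i\) lies in the first part, and that \(\varepsilon_{kl}=0\) for nonadjacent mutable vertices. Suppose also that there are frozen vertices \(k^\circ\) such that \(\varepsilon_{l,k^\circ}=-\delta_{lk}\) for all \(k,l\in J_{\mathrm{ex}}\). Then
\[
 \operatorname{Spec}\mathcal A\cong
 Y_\Gamma\times(\CC^\times)^{|J|-2|J_{\mathrm{ex}}|}.
\]
\end{lemma}

\begin{proof}
Each mutable vertex is a source or a sink of the mutable quiver. Hence Theorem~\ref{thm:BFZ} applies, and the relations read
\(x_kx_k'=p_k\prod_{l\sim k}x_l+p_k'\),
where \(p_k,p_k'\) are monomials in the frozen variables. After \(x_k'\) is replaced by \(x_k'/p_k\), they become \(P_k=p_k'/p_k\). The ratio \(p_k'/p_k\) is \(x_{k^\circ}^{\pm1}\) times a Laurent monomial in the frozen variables other than the \(x_{l^\circ}\). We may therefore take these ratios as coordinates in place of the \(x_{k^\circ}\), and eliminate them.
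\end{proof}

\section{Braid varieties}\label{sec:braid}

We follow \cite{CGGLSS}. Write \(xB^+\xrightarrow{w}yB^+\) if \(x^{-1}y\in B^+wB^+\). For a word \(\beta=(i_1,\ldots,i_r)\) with Demazure product \(\delta(\beta)\), the braid variety \(X(\beta)\) consists of the chains
\[
 B^+\xrightarrow{s_{i_1}}F_1\xrightarrow{s_{i_2}}\cdots
 \xrightarrow{s_{i_r}}F_r=\delta(\beta)B^+.
\]

\begin{lemma}\label{lem:richardson}
Let \(\mathbf u\) and \(\mathbf w\) be reduced words for \(u\) and \(w\). If \(\delta(\mathbf u\mathbf w)=w_0\), then \(X(\mathbf u\mathbf w)\cong\Ri_{w_0w^{-1},u}\).
\end{lemma}

\begin{proof}
A chain of reduced type is determined by its ends. Thus \(X(\mathbf u\mathbf w)\) is the variety of flags \(xB^+\) with \(x\in B^+uB^+\) and \(x^{-1}w_0\in B^+wB^+\). The latter condition says that \(x\in B^-w_0w^{-1}B^+\).
\end{proof}

\subsection{Right inductive weaves and Lusztig cycles}

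The right inductive weave reads \(\beta\) from left to right. It maintains a reduced word \(\eta\) for the Demazure product of the letters read so far. A step is \emph{hollow} if it increases the length of this product, and its letter is then appended to \(\eta\). Otherwise the step is \emph{solid}. In that case commutation moves and braid moves are applied until \(\eta\) ends with the new letter, and the two equal letters are merged at a trivalent vertex. Let \(J\) be the set of solid steps, in their natural order.

The \emph{Lusztig cycle} \(\gamma_e\) of \(e\in J\) assigns a nonnegative weight to each letter of \(\eta\). It is zero before step \(e\). Just after that step it has weight \(1\) on the last letter and \(0\) elsewhere. It then evolves as follows.
\begin{enumerate}
\item A hollow step appends the weight \(0\), and a commutation move carries the weights with the letters.
\item A braid move replaces three consecutive weights by
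\begin{equation}\label{eq:tropical}
 (c_1,c_2,c_3)\longmapsto(c_2+c_3-\mu,\ \mu,\ c_1+c_2-\mu),
 \qquad \mu=\min(c_1,c_3).
\end{equation}
\item At the trivalent vertex of a later solid step \(f\), the last weight is replaced by \(0\). We denote its value before the replacement by \(d_{ef}\).
\end{enumerate}
The vertex \(e\) is \emph{mutable} if \(\gamma_e\) is zero on the final word, and \emph{frozen} otherwise. With \(d_{ef}=0\) for \(e\geq f\), the matrix \(A_\beta=(d_{ef})\) is the one used in \cite{Bi}.

\subsection{Intersection numbers}

For triples \(c,c'\), let \(D(c,c')\) be the determinant with rows \((1,1,1)\), \(c\), \(c'\). The local intersection number of two cycles is \(0\) at a commutation move. At a braid move it is half of the value of \(D\) on the incoming weights minus half of its value on the outgoing weights. At a trivalent vertex it is \(D(c,c')\), where each triple lists the last weight before the step, the last weight after it, and the weight \(0\) of the new letter.

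For \(\eta=(j_1,\ldots,j_k)\), put \(\rho^\eta_a=s_{j_1}\cdots s_{j_{a-1}}(\alpha_{j_a})\). The boundary intersection number of weights \(c,c'\) on \(\eta\) is
\[
 \sharp_\eta(c,c')=\frac12\sum_{a<b}(c_ac_b'-c_bc_a')(\rho_a^\eta,\rho_b^\eta).
\]
Let \(\varepsilon_{ee'}\) be the sum of all local intersection numbers of \(\gamma_e\) and \(\gamma_{e'}\) and of their boundary intersection number on the final word.

\begin{theorem}[{\cite[Theorem~1.1]{CGGLSS}}]\label{thm:CGGLSS}
The ring \(\CC[X(\beta)]\) is the cluster algebra of the seed with vertex set \(J\), with the frozen vertices just defined, and with exchange matrix \((\varepsilon_{ee'})\).
\end{theorem}

\section{Matrices for right inductive weaves}\label{sec:matrix}

\subsection{The exchange matrix}

Write \(I-A_\beta=(\kappa_{ef})\). Thus \(\kappa_{ef}\) is the change in the last weight of \(\gamma_e\) at the trivalent vertex \(f\). Let \(\rho_f\) be the root of the last letter at that vertex, and put
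\[
 \chi_e^-(g):=\sum_{f<g}\kappa_{ef}\rho_f,\qquad
 \chi_e^+(g):=\sum_{f\leq g}\kappa_{ef}\rho_f,\qquad
 \theta_e(g):=\tfrac12\bigl(\chi_e^-(g)+\chi_e^+(g),\rho_g\bigr).
\]
The next formula is the counterpart, for the exchange matrix, of Bi's expression for the commutation matrix in terms of \((I-A_\beta)^{-1}\). It is also close to the description of the cluster \(2\)-form in \cite{GLSB}.

\begin{proposition}\label{pro:exchange}
For \(e,e'\in J\), one has
\begin{equation}\label{eq:eps}
 \varepsilon_{ee'}=\frac12\sum_{f,g\in J}\sgn(g-f)\,
 \kappa_{ef}\kappa_{e'g}(\rho_f,\rho_g).
\end{equation}
If \(e\) is mutable, then
\begin{equation}\label{eq:theta}
 \varepsilon_{ee'}=\sum_{g\in J}\kappa_{e'g}\,\theta_e(g).
\end{equation}
\end{proposition}

\begin{proof}
Let \(c,c'\) be the weights of \(\gamma_e,\gamma_{e'}\) on the current word \(\eta\). Put \(\chi=\sum_ac_a\rho_a^\eta\), and define \(\chi'\) similarly. Let \(\Omega\) be the sum of \(\sharp_\eta(c,c')\) and the local intersection numbers met so far. Initially \(\Omega=0\), and finally \(\Omega=\varepsilon_{ee'}\).

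Hollow steps and commutation moves change none of \(\chi,\chi',\Omega\). A braid move reverses three roots \(\alpha,\alpha+\alpha',\alpha'\) with \((\alpha,\alpha')=-1\). Rule \eqref{eq:tropical} preserves the weighted sum of these three roots. Hence it preserves \(\chi\), \(\chi'\), and the part of \(\sharp_\eta\) involving other letters. The part involving only the three letters equals half of \(D\) on their weights. Its change cancels the local intersection number, so \(\Omega\) is preserved.

Consider a trivalent vertex \(g\). Let \(a,a'\) be the last weights before it, and abbreviate \(\kappa=\kappa_{eg}\), \(\kappa'=\kappa_{e'g}\), \(\rho=\rho_g\). The vector \(\chi\) increases by \(\kappa\rho\); by induction, its value before the vertex is therefore \(\chi_e^-(g)\). The local intersection number is \(a\kappa'-a'\kappa\), while \(\sharp_\eta\) increases by
\[
 \tfrac12\kappa'(\chi-a\rho,\rho)-\tfrac12\kappa(\chi'-a'\rho,\rho).
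\]
Since \((\rho,\rho)=2\), the quantity \(\Omega\) increases by
\(\tfrac12\kappa'(\chi_e^-(g),\rho)-\tfrac12\kappa(\chi_{e'}^-(g),\rho)\).
Summing over \(g\) gives \eqref{eq:eps}.

If \(e\) is mutable, the final value \(\sum_f\kappa_{ef}\rho_f\) of \(\chi\) is zero. Then
\(\sum_f\sgn(g-f)\kappa_{ef}\rho_f=\chi_e^-(g)+\chi_e^+(g)\),
and \eqref{eq:theta} follows.
\end{proof}

\subsection{Lusztig cycles in type \texorpdfstring{\(A\)}{A}}

We write permutations in one-line notation and call their entries \emph{labels}. The letter \(i\) compares the labels in positions \(i\) and \(i+1\). If they increase, the step is hollow and interchanges them. If they form a decreasing pair \((p,p')\), the step is solid and leaves them in place. We then call \([p',p]\subset\mathbb R\) the \emph{interval} of the step.

Similarly, each letter of a reduced word is a \emph{crossing} \((p,p')\), with \(p>p'\), which moves \(p\) to the left of \(p'\). Two labels cross at most once. In both cases the root is \(\epsilon_{p'}-\epsilon_p\), and we call it the root of the interval \([p',p]\).

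The following description is a version, for Lusztig cycles, of the monotone curves of \cite{GLSBS}.

\begin{definition}\label{def:thin}
A system of weights on a reduced word is \emph{thin} if all weights are \(0\) or \(1\) and the intervals of the crossings of weight \(1\) have disjoint interiors. The connected components of the union of these intervals are its \emph{pieces}. The largest and smallest labels of a piece are its \emph{top} and \emph{bottom}.

Each label \(q\) in the interior of a piece has a \emph{side}. If \(q\) is interior to the interval of a crossing of weight \(1\), then \(q\) is \emph{left} or \emph{right} according to its position when that crossing takes place. Otherwise there are crossings \((a,q)\) and \((q,c)\) of weight \(1\). In this case \(q\) is \emph{left} if \((a,q)\) comes first, and \emph{right} otherwise.
\end{definition}

\begin{lemma}\label{lem:invariance}
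Commutation moves and braid moves preserve thinness, pieces, and sides.
\end{lemma}

\begin{proof}
This is clear for commutation moves. A braid move involves three labels \(a>b>c\), and its middle crossing is \((a,c)\). By \eqref{eq:tropical}, the weights of the three crossings do not change, except that weight \(1\) on \((a,c)\) is exchanged with weight \(1\) on both \((a,b)\) and \((b,c)\). Thinness and pieces are therefore preserved.

Any other label stands on the same side of all three crossings. Moreover, the order between one of these crossings and a crossing outside the move is unchanged. It remains to examine the side of \(b\) in the exceptional case. The label \(b\) stands to the left of \((a,c)\) exactly when the order is \((b,c),(a,c),(a,b)\). The move reverses this order, so that \((a,b)\) comes first. Thus \(b\) is left before the move if and only if it is left after it.
\end{proof}

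\begin{lemma}\label{lem:last}
Consider thin weights on a reduced word with last crossing \((p,p')\). This crossing has weight \(1\) if and only if \([p',p]\) lies in a piece, \(p\) is its top or is left, and \(p'\) is its bottom or is right.
\end{lemma}

\begin{proof}
Necessity follows from Definition~\ref{def:thin}. For sufficiency, let \(q_0>\cdots>q_k\) be the labels for which the crossings \((q_{s-1},q_s)\) have weight \(1\) and make up the piece. Choose \(s\) and \(t\) with
\[
 q_s<p\leq q_{s-1},\qquad q_{t+1}\leq p'<q_t.
\]
Then \(t\geq s-1\). Just after the crossing \((q_{s-1},q_s)\), the label \(p\) equals \(q_{s-1}\) or stands to its left. So \(p\) is to the left of \(q_s\) from then on. Likewise, just after \((q_t,q_{t+1})\), the label \(p'\) equals \(q_{t+1}\) or stands to its right. So \(p'\) is to the right of \(q_t\) from then on.

Suppose that \(t\geq s\). Then \(q_s\) and \(q_t\) lie strictly between \(p'\) and \(p\). At the end of the word \(p\) and \(p'\) are adjacent, so \(q_t\) is to their left and \(q_s\) is to their right. This is impossible, because consecutive labels among \(q_s,\ldots,q_t\) have crossed.

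Hence \(t=s-1\). Just after \((q_{s-1},q_s)\), the label \(p\) is already to the left of \(p'\). That crossing must therefore be the last one.
\end{proof}

We say that \(f\) \emph{cuts} \(e\) if \(d_{ef}\neq0\). By the pieces of \(e\) we mean those of \(\gamma_e\).

\begin{proposition}\label{pro:cut}
Every Lusztig cycle is thin. Just after step \(e\), the only piece of \(e\) is its interval. A later solid step \(f=(p,p')\) cuts \(e\) if and only if the following conditions hold.
\begin{enumerate}
\item The interval \([p',p]\) lies in a current piece of \(e\).
\item The label \(p\) is the top of this piece, or stood to the left of the compared pair at step \(e\).
\item The label \(p'\) is the bottom of this piece, or stood to the right of the compared pair at step \(e\).
\end{enumerate}
In that case \(d_{ef}=1\), and the new pieces are the components of positive length left after removing the interior of \([p',p]\). No other step changes the pieces. Finally, \(\chi_e^-(g)\) and \(\chi_e^+(g)\) are the sums of the roots of the pieces of \(e\) before and after \(g\).
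\end{proposition}

\begin{proof}
At step \(e\) the cycle consists of the last crossing, so the side of each label is its position at that step. Appending a crossing of weight \(0\) changes nothing. Erasing the last weight removes its interval and keeps the sides of the labels that remain interior. Lemmas~\ref{lem:invariance} and~\ref{lem:last} now give the result by induction.
\end{proof}

\section{Braid words associated with graphs}\label{sec:words}

Throughout this section, \(\Gamma\) is a bipartite graph. Its parts are indexed by \(i\in[m]\) and \(j\in[n]\), and its edge set is \(E\).

\subsection{Passes}

We specify a permutation \(u\) and a word \(\mathbf w\) together, by \emph{introducing} the labels one at a time. The \(k\)-th label introduced occupies position \(N+1-k\) of \(u\). On introducing the label in position \(a\), we append to \(\mathbf w\) a possibly empty run \((a,a+1,\ldots,b)\), called a \emph{pass}. The word \(\mathbf w\) is reduced, because two wires of its wiring diagram can cross only during the pass of the one that starts further left. Words of a similar shape are used in \cite{Ing}.

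Put \(\beta=\mathbf u\mathbf w\), where \(\mathbf u\) is a reduced word for \(u\). All steps of \(\mathbf u\) are hollow. While \(\mathbf w\) is read, the labels introduced so far form the \emph{current list}, and all other labels stand to its left. A pass starts at the left end of the current list and \emph{carries} the smallest label met so far. It moves past a larger label by a hollow step. On meeting a smaller label it makes a solid step, which we call a \emph{touch}, and then carries the smaller label.

\subsection{The word}

We use \(N=3m+4n+2|E|\) labels:
\[
 h_i,a_i,z_i\ \ (i\in[m]),\qquad
 y_j,y_j',b_j,c_j\ \ (j\in[n]),\qquad
 t_{ij},r_{ij}\ \ (i\sim j).
\]
If the neighbors of \(j\) are \(i_1<\cdots<i_k\), then \emph{band} \(j\) consists of the consecutive labels
\[
 y_j>t_{i_kj}>\cdots>t_{i_1j}>y_j'>b_j>c_j>r_{i_1j}>\cdots>r_{i_kj}.
\]
The labels are identified with \(N,N-1,\ldots,1\) in the order
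\[
 h_m>a_m>\cdots>h_1>a_1>\text{band }1>\cdots>\text{band }n>z_1>\cdots>z_m.
\]

We first introduce \(c_n,b_n,\ldots,c_1,b_1\), with empty passes. The current list is then decreasing. We next perform \emph{stage} \(i\) for \(i=1,\ldots,m\). Let \(j_1<\cdots<j_k\) be the neighbors of \(i\), and put
\[
 (q_1,\ldots,q_{k+1}):=(t_{ij_1},\ldots,t_{ij_k},z_i).
\]
\begin{enumerate}[label=(\alph*)]
\item For \(\nu=1,\ldots,k\), introduce \(q_\nu\). Leave \(q_1\) at the left end. For \(\nu>1\), carry \(q_\nu\) to the place just after the last label of band \(j_{\nu-1}\).
\item Introduce \(z_i\) with an empty pass. Introduce \(a_i\) and let it touch \(z_i\). If \(k>0\), carry \(z_i\) to the place just after the last label of band \(j_k\).
\item Introduce \(h_i\). Let it touch \(a_i\), let \(a_i\) touch \(q_1\), and carry \(q_1\) past all larger labels.
\item For \(\nu=1,\ldots,k\), introduce \(r_{ij_\nu}\) and carry it past all larger labels. It now stands just before \(q_{\nu+1}\). Let it touch \(q_{\nu+1}\), and carry \(q_{\nu+1}\) past all larger labels.
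\end{enumerate}
In (a) and (b), every label passed is larger than the carried label. In (c) and (d), the labels \(q_1,\ldots,q_{k+1}\) reach their sorted positions one after another. Thus the current list is again decreasing at the end of the stage, and the only solid steps are the touches listed.

Finally, for \(j=1,\ldots,n\), with neighbors \(i_1<\cdots<i_k\), we make two passes.
\begin{enumerate}[label=(\alph*),start=5]
\item Introduce \(y_j\), carry it past all larger labels, and continue as far as \(c_j\). The touches are the consecutive pairs in
\(y_j>t_{i_kj}>\cdots>t_{i_1j}>b_j>c_j\).
\item Introduce \(y_j'\), carry it past all larger labels, and continue to the end of band \(j\). The touches are the consecutive pairs in
\(y_j'>b_j>c_j>r_{i_1j}>\cdots>r_{i_kj}\).
\end{enumerate}
Both passes leave the list decreasing. Denote the resulting word by \(\beta_\Gamma=\mathbf u\mathbf w\). Its Demazure product is \(w_0\).

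We name some of its solid steps. Let \(\sfa_i\) be the touch \((a_i,z_i)\) in (b), and let \(\sfa_i^\circ\) be the touch \((h_i,a_i)\). The remaining touches of stage \(i\) are its \emph{gap steps}. The touches in (e) and (f) are \emph{band steps}. Let \(\sfb_j\) and \(\sfb_j^\dagger\) be the touches \((b_j,c_j)\) in (e) and (f), respectively, and let \(\sfb_j^\circ\) be the touch \((y_j',b_j)\).

\begin{example}
If \(\Gamma\) is a single edge, then \(N=9\), \(u=572981643\), and
\[
 \mathbf w=(5,6,7,8)(4,5)(3,4,5,6,7,8)(2,3,4,5,6)(1,2,3,4,5,6,7).
\]
The solid steps, in order, are
\[
 (8,1),(9,8),(8,6),(2,1),(7,6),(6,4),(4,3),(5,4),(4,3),(3,2).
\]
The first is \(\sfa_1\). It is cut by the third, fourth, sixth, seventh, and tenth steps, whose intervals cover \([1,8]\). The seventh is \(\sfb_1\), and it is cut by the ninth.
\end{example}

\subsection{The seed}

\begin{lemma}\label{lem:mutable}
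The step \(\sfb_j\) is cut only by \(\sfb_j^\dagger\). The steps \(\sfa_i^\circ\) and \(\sfb_j^\circ\) are never cut. The step \(\sfa_i\) is cut precisely by the gap steps of stage \(i\) and, for each \(j\sim i\), by the band steps along the path
\begin{equation}\label{eq:path}
 t_{ij}>\cdots>t_{i_1j}>b_j>c_j>r_{i_1j}>\cdots>r_{ij},
\end{equation}
where the pair \((b_j,c_j)\) stands for \(\sfb_j\). The mutable vertices are exactly the \(\sfa_i\) and the \(\sfb_j\).
\end{lemma}

\begin{proof}
We apply Proposition~\ref{pro:cut}. The only later step whose interval lies in \([c_j,b_j]\) is \(\sfb_j^\dagger\), and it removes this piece. No later step has its interval inside that of \(\sfa_i^\circ\) or \(\sfb_j^\circ\). This proves the first two assertions.

We claim that a step \(f\) of stage \(i'\) never cuts a step \(e\) of a stage \(i<i'\). By induction, the pieces of \(e\) have not changed since the end of stage \(i\). The smaller label of \(f\) is introduced in stage \(i'\). It is therefore not the bottom of such a piece, and it stood to the left at step \(e\). Condition (3) of Proposition~\ref{pro:cut} fails, as claimed.

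At step \(\sfa_i\), the compared pair is at the left end of the current list. Hence the labels introduced earlier stand to its right, and those introduced later stand to its left. In a gap step of stage \(i\), the larger label is \(a_i\) or is introduced later, and the smaller label is \(z_i\) or was introduced earlier. The intervals of these steps are disjoint. So all of them cut \(\sfa_i\), leaving the pieces \([r_{ij},t_{ij}]\) for \(j\sim i\). By the claim, these pieces persist until the band steps.

Fix \(j\sim i\). The steps of (e) before the path \eqref{eq:path} do not lie in the piece. In each step of the path, the larger label is the current top, and the smaller label was introduced before \(\sfa_i\) or is the bottom. So each of these steps cuts \(\sfa_i\). After (e) the piece is \([r_{ij},c_j]\), which is unaffected by \(\sfb_j^\circ\) and \(\sfb_j^\dagger\). The last step of the path removes it. This proves the third assertion and shows that \(\sfa_i\) is mutable.

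It remains to show that the gap steps and the band steps other than the \(\sfb_j\) are frozen. A gap step is not cut in its own stage, where the later intervals are disjoint from its own. By the claim, it is not cut in a later stage. Its endpoints do not lie in a common band, so its interval is not covered by the intervals of band steps. It is therefore frozen.

A band step other than \(\sfb_j\) contains the interval of a later step only if it is the step of (e) with smaller label \(b_j\). That later interval is \([b_j,y_j']\), which is strictly smaller. So these band steps are frozen as well.
\end{proof}

\begin{proposition}\label{pro:realization}
The variety \(X(\beta_\Gamma)\) is an open Richardson variety of \(\mathrm{SL}_N\), where \(N=3m+4n+2|E|\). It is isomorphic to the product of \(Y_\Gamma\) and an algebraic torus.
\end{proposition}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:richardson}. For the second, we check the hypotheses of Lemma~\ref{lem:model} by means of \eqref{eq:theta} and Lemma~\ref{lem:mutable}, and then apply Theorem~\ref{thm:CGGLSS}. The roots of two intervals pair to \(2\) if the intervals are equal, and to \(1\) if they are distinct with a common top or bottom. They pair to \(-1\) if the top of one is the bottom of the other, and to \(0\) otherwise.

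\smallskip
\noindent\emph{The rows indexed by \(\sfb_j\).}
The function \(\theta_{\sfb_j}\) takes the values \(1,-1,1\) at \(\sfb_j,\sfb_j^\circ,\sfb_j^\dagger\), and vanishes elsewhere. Hence
\[
 \varepsilon_{\sfb_j,e}
 =\kappa_{e,\sfb_j}-\kappa_{e,\sfb_j^\circ}+\kappa_{e,\sfb_j^\dagger}.
\]
For \(e=\sfa_i\) this is \(-1\) if \(i\sim j\), and \(0\) otherwise. It is \(0\) for \(e=\sfb_{j'}\) and for \(e=\sfa_i^\circ\), and it is \(-\delta_{jj'}\) for \(e=\sfb_{j'}^\circ\).

\smallskip
\noindent\emph{The rows indexed by \(\sfa_i\).}
At step \(\sfa_i^\circ\), the only piece of \(\sfa_i\) is \([z_i,a_i]\). At the steps \(\sfa_{i'}^\circ\) with \(i'\neq i\), and at the steps \(\sfb_j^\circ\), neither compared label is an endpoint of a piece of \(\sfa_i\). As these steps are never cut, we get
\[
 \varepsilon_{\sfa_i,\sfa_{i'}^\circ}=-\delta_{ii'},\qquad
 \varepsilon_{\sfa_i,\sfb_j^\circ}=0.
\]

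Now let \(i<i'\). The function \(\theta_{\sfa_i}\) vanishes on the steps of stage \(i'\), and on the steps of band \(j\) when \(j\not\sim i\). Suppose that \(j\) is adjacent to both \(i\) and \(i'\). The path \eqref{eq:path} for \(i'\) contains the path for \(i\), together with the preceding step, whose smaller label is \(t_{ij}\). On that preceding step \(\theta_{\sfa_i}=-1\). On each step of the path for \(i\) except the last, \(\theta_{\sfa_i}=\frac12(1-1)=0\). On the last one \(\theta_{\sfa_i}=\frac12(2+0)=1\), and on the other steps of the path for \(i'\) it vanishes. All these steps have \(\kappa_{\sfa_{i'},g}=-1\), so their contributions cancel. Therefore \(\varepsilon_{\sfa_i,\sfa_{i'}}=0\).
\end{proof}

\section{Retracts of open Richardson varieties}\label{sec:retract}

\subsection{The section}

Let \(\Gamma\) be a graph on \(V\). If \(k\sim l\) and \(x_k=x_l=0\), then \(P_k=0\). Hence \((x,x')\mapsto x\) defines a morphism \(Y_\Gamma\to Z_\Gamma\).

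This morphism need not have a continuous section. For a single edge, \(Z_\Gamma=\CC^2\setminus\{0\}\) is simply connected. A section would make \(P_1\) a nowhere vanishing function on it that equals \(-x_2\) on the line \(x_1=0\), which is impossible. We remove this winding by pairing each coordinate with its conjugate.

Let \(\widetilde\Gamma\) be the graph on \(V\times\{+,-\}\) in which both copies of \(k\) are adjacent to both copies of \(l\) whenever \(k\sim l\), and which has no other edges.

\begin{lemma}\label{lem:section}
The morphism \(Y_{\widetilde\Gamma}\to Z_\Gamma\), \((x,x')\mapsto(x_{k,+})_{k\in V}\), has a continuous section.
\end{lemma}

\begin{proof}
For \(x\in Z_\Gamma\), set
\[
 x_{k,+}=x_k,\qquad x_{k,-}=\overline{x_k},\qquad
 x'_{k,+}=-\overline{x_k},\qquad x'_{k,-}=-x_k.
\]
Then
\[
 P_{k,+}=P_{k,-}=-|x_k|^2-\prod_{l\sim k}|x_l|^2.
\]
If \(x_k=0\), then \(x_l\neq0\) for every neighbor \(l\) of \(k\). Thus the right-hand side is always negative.
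\end{proof}

\begin{theorem}\label{thm:retract}
Let \(\Gamma\) be bipartite, with parts of sizes \(m,n\) and edge set \(E\). For \(N=6m+8n+8|E|\), there are \(v\leq w\) in \(S_N\), a morphism \(\pi\colon\Ri_{v,w}\to Z_\Gamma\), and a continuous map \(s\colon Z_\Gamma\to\Ri_{v,w}\) with \(\pi s=\mathrm{id}\).
\end{theorem}

\begin{proof}
The graph \(\widetilde\Gamma\) is bipartite, with parts of sizes \(2m,2n\) and with \(4|E|\) edges. By Proposition~\ref{pro:realization}, the product of \(Y_{\widetilde\Gamma}\) and a torus is an open Richardson variety of \(\mathrm{SL}_N\). Apply Lemma~\ref{lem:section}, using the identity element in the torus factor.
\end{proof}

The inclusion \(S_N\subset S_{N+1}\) does not change open Richardson varieties. We may therefore increase \(N\) in this statement and in those below.

\subsection{Stable summands}

Let \(\Ind(\Gamma)\) be the simplicial complex of independent sets of \(\Gamma\). A point lies in \(Z_\Gamma\) exactly when its vanishing coordinates form a face of \(\Ind(\Gamma)\). Hence \(Z_\Gamma\) deformation retracts onto the moment-angle complex of \(\Ind(\Gamma)\) \cite[Theorem~4.7.5]{BP}. The splitting theorem of \cite{BBCG} gives
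\begin{equation}\label{eq:splitting}
 \Sigma Z_\Gamma\simeq
 \bigvee_{\varnothing\neq U\subseteq V}\Sigma^{|U|+2}\Ind(\Gamma|_U).
\end{equation}

We also need the following known lemma.

\begin{lemma}[{\cite{NR}}]\label{lem:suspension}
Let \(m,n\geq1\), and let \(K\) be the complex generated by subsets \(\sigma_1,\ldots,\sigma_n\) of \([m]\). Let \(\Gamma\) be the bipartite graph in which \(i\sim j\) if and only if \(i\notin\sigma_j\). Then \(\Ind(\Gamma)\simeq\Sigma K\).
\end{lemma}

\begin{proof}
The complex \(\Ind(\Gamma)\) is the union of the simplex on \([m]\) and the union \(L\) of the closed stars of the vertices \(j\). These two subcomplexes intersect in \(K\). Every intersection of the stars is a cone, so \(L\) is contractible by the nerve theorem.
\end{proof}

\begin{corollary}\label{cor:stable}
For \(K\) and \(\Gamma\) as in Lemma~\ref{lem:suspension}, and \(v,w\) as in Theorem~\ref{thm:retract}, the space \(\Sigma^{m+n+3}K\) is a homotopy retract of \(\Sigma\Ri_{v,w}\). In particular, for every field \(\Bbbk\) and every \(k\), the space \(\widetilde H_k(K;\Bbbk)\) is a direct summand of
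\[
 \Ext_{\Bbbk}^{\ell(v,w)-m-n-2-k}(\Delta_v,\Delta_w).
\]
\end{corollary}

\begin{proof}
Take the summand \(U=V\) in \eqref{eq:splitting}, and apply Lemma~\ref{lem:suspension}, Theorem~\ref{thm:retract}, and \eqref{eq:ext}.
\end{proof}

For the estimates, it is more economical to describe a complex by its nonfaces.

\begin{corollary}\label{cor:nonfaces}
For each \(b\geq1\) there is a constant \(C_b\) with the following property. Let \(K\) be a simplicial complex on \([m]\) whose minimal nonfaces have at most \(b\) elements. If \(N\geq C_bm^b\), then there are \(v\leq w\) in \(S_N\) such that every group \(\widetilde H_k(K;\ZZ)\) is a direct summand of a group \(H^{k'}(\Ri_{v,w};\ZZ)\).
\end{corollary}

\begin{proof}
We may assume that \(K\) is not the full simplex. Let \(\tau_1,\ldots,\tau_n\) be its minimal nonfaces, so that \(n=O(m^b)\). The complements \(\sigma_j=[m]\setminus\tau_j\) generate the Alexander dual \(K^\vee\). The graph of Lemma~\ref{lem:suspension} has \(\sum_j|\tau_j|\leq bn\) edges. Now apply Corollary~\ref{cor:stable} to \(K^\vee\), and use the duality \(\widetilde H_k(K;\ZZ)\cong\widetilde H^{m-k-3}(K^\vee;\ZZ)\) \cite{BT}.
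\end{proof}

\section{Torsion, Massey products, and vector bundles}\label{sec:applications}

\subsection{Prescribed torsion}

That moment-angle complexes can have arbitrary torsion was shown by Bosio and Meersseman \cite{BM}. To control the size of the examples, we use a theorem of Newman.

\begin{theorem}[{\cite{New}}]\label{thm:newman}
For every \(d\geq2\) there is a constant \(C\) such that each nontrivial finite abelian group \(H\) is the torsion subgroup of \(H_{d-1}(K;\ZZ)\) for a simplicial complex \(K\) with at most \(C(\log|H|)^{1/d}\) vertices.
\end{theorem}

\begin{theorem}\label{thm:torsion}
Let \(\epsilon>0\) and let \(N\) be sufficiently large. Every finite abelian group \(H\) with \(|H|\leq\exp(N^{1-\epsilon})\) is a direct summand of \(H^k(\Ri_{v,w};\ZZ)\) for some \(v\leq w\) in \(S_N\) and some \(k\).
\end{theorem}

\begin{proof}
Choose \(d\geq2\) with \((1-\epsilon)(1+2/d)<1\). Take \(K\) from Theorem~\ref{thm:newman} and replace it by its \(d\)-skeleton, which does not change \(H_{d-1}\). Its minimal nonfaces then have at most \(d+2\) elements. Its number \(m\) of vertices satisfies
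\[
 m^{d+2}=O\bigl((\log|H|)^{1+2/d}\bigr)=o(N).
\]
Corollary~\ref{cor:nonfaces} applies for large \(N\).
\end{proof}

\begin{corollary}\label{cor:ext}
Let \(\epsilon>0\) and let \(N\) be sufficiently large. For every prime \(p\leq\exp(N^{1-\epsilon})\), there are \(v\leq w\) in \(S_N\) and \(i\geq0\) such that
\(\dim\Ext^i_{\FF_p}(\Delta_v,\Delta_w)>\dim\Ext^i_{\QQ}(\Delta_v,\Delta_w)\).
\end{corollary}

\begin{proof}
Take \(H=\ZZ/p\) in Theorem~\ref{thm:torsion}. By the universal coefficient theorem, the \(k\)-th Betti number of \(\Ri_{v,w}\) is larger over \(\FF_p\) than over \(\QQ\). Now use \eqref{eq:ext}.
\end{proof}

\subsection{Torsion of doubly exponential order}

A join of small complexes has few minimal nonfaces, but it can have homology of exponentially large rank. We place such joins over a circle, with a monodromy of large order.

\begin{theorem}\label{thm:double}
There is \(c>0\) such that, for all sufficiently large \(N\), the integral cohomology of some open Richardson variety of \(\mathrm{SL}_N\) has an element of finite order at least \(\exp\exp(N^c)\).
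\end{theorem}

\begin{proof}
Let \(p_1,\ldots,p_r\) be the first \(r\) primes, and put \(L=p_1\cdots p_r\). In what follows the index \(a\) runs over \(\ZZ/3\).

For \(1\leq k\leq r\), let \(T^k\) be the cycle with vertex set \(\ZZ/3p_k\). Let \(T^k_a\) be the union of its edges \(\{x,x+1\}\) with \(x\equiv a\pmod3\). Each \(T^k_a\) consists of \(p_k\) disjoint edges. Each pairwise intersection consists of \(p_k\) points, and its inclusion into either subcomplex is a homotopy equivalence. Going once around \(\ZZ/3\) permutes the components cyclically. Thus the reduced group \(\widetilde H_0\) is isomorphic to \(\ZZ[\zeta_{p_k}]\), with monodromy given by multiplication by \(\zeta_{p_k}\).

Let \(T^0\) be the mapping torus of a double covering of the circle. Cut it along three disjoint circles into a M\"obius band \(T^0_0\) and two annuli \(T^0_1,T^0_2\). Fix a triangulation for which these are subcomplexes. Of the six inclusions of the circles, five are homotopy equivalences and one has degree \(\pm2\).

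Form the joins
\[
 K_a:=T^0_a*T^1_a*\cdots*T^r_a,\qquad K:=K_0\cup K_1\cup K_2.
\]
Intersections of the \(K_a\) are computed factor by factor, so the triple intersection is empty. By the K\"unneth formula, each \(K_a\) and each pairwise intersection has reduced homology only in degree \(r+1\), where it is
\[
 \bigotimes_{k=1}^r\ZZ[\zeta_{p_k}]\cong\ZZ[\zeta_L].
\]
The Mayer--Vietoris sequence identifies \(H_{r+1}(K;\ZZ)\) with the cokernel of
\[
 \bigoplus_aH_{r+1}(K_a\cap K_{a+1})\longrightarrow\bigoplus_aH_{r+1}(K_a).
\]
Five of the six component maps are isomorphisms. Eliminating them gives
\[
 H_{r+1}(K;\ZZ)\cong\ZZ[\zeta]/(1-x\zeta)\cong\ZZ/\Phi_L(x)\ZZ,
\]
where \(x=\pm2\), \(\zeta\) is a primitive \(L\)-th root of unity, and \(\Phi_L\) is the cyclotomic polynomial. The order of this cyclic group is
\[
 2^{\varphi(L)}\prod_{d\mid L}(1-x^{-d})^{\mu(L/d)}
 \geq2^{\varphi(L)}\prod_{d\geq1}(1-2^{-d})
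 >2^{\varphi(L)-2},
\]
and \(\varphi(L)\geq2^{r-1}\).

Since \(p_r=O(r^2)\), the complex \(K\) has \(O(r^3)\) vertices. A minimal nonface of \(K_a\) is a minimal nonface of one factor, so it has at most \(4\) elements. A minimal nonface of \(K\) is a union of three such sets, so it has at most \(12\) elements. By Corollary~\ref{cor:nonfaces}, the cyclic group above occurs for \(\mathrm{SL}_N\) once \(N\geq Cr^{36}\), with an absolute constant \(C\). Taking the largest such \(r\) proves the theorem, for any \(c<1/36\).
\end{proof}

\subsection{Massey products}

Nontrivial Massey products in moment-angle complexes were found by Baskakov \cite{Bas}. The example below is of the six-vertex kind studied by Denham and Suciu \cite{DS}.

\begin{theorem}\label{thm:massey}
Some open Richardson variety of \(\mathrm{SL}_{82}\) has three classes in \(H^3(-;\QQ)\) whose Massey product is defined and does not contain zero. In particular, it is not formal.
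\end{theorem}

\begin{proof}
Let \(\Gamma\) be the path with vertices \(1,\ldots,6\) in this order. Theorem~\ref{thm:retract} gives \(N=82\). Massey products are natural and \(\pi s=\mathrm{id}\), so it suffices to find the classes on \(Z_\Gamma\) and pull them back by \(\pi\).

By \cite[Section~4.5]{BP}, the rational cochain algebra of \(Z_\Gamma\) is quasi-isomorphic to
\[
 \Lambda[\omega_1,\ldots,\omega_6]\otimes
 \QQ[\tau_1,\ldots,\tau_6]/(\tau_k\tau_{k+1}\mid1\leq k\leq5),
 \qquad d\omega_k=\tau_k,
\]
with \(\deg\omega_k=1\) and \(\deg\tau_k=2\). This algebra is multigraded. Its part of squarefree multidegree \(U\) is, up to a shift and signs, the reduced simplicial cochain complex of \(\Ind(\Gamma|_U)\). The monomial \(\prod_{k\in\sigma}\tau_k\prod_{k\in U\setminus\sigma}\omega_k\) corresponds to the cochain dual to the face \(\sigma\).

Take the cocycles \(\xi_1=\omega_1\tau_2\), \(\xi_2=\tau_3\omega_4\), and \(\xi_3=\tau_5\omega_6\). Then
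\[
 \xi_1\xi_2=0,\qquad \xi_2\xi_3=d(\omega_3\omega_4\tau_5\omega_6).
\]
Their Massey product is therefore represented by \(\pm\tau_2\tau_5\omega_1\omega_3\omega_4\omega_6\). This is the cochain dual to the edge \(\{2,5\}\) of \(\Ind(\Gamma)\). It takes the value \(\pm1\) on the cycle with successive vertices \(2,5,1,4\), so its class is nonzero.

In this multidegree, the indeterminacy comes from the cohomology in multidegrees \(\{1,2,3,4\}\) and \(\{3,4,5,6\}\). Both vanish, since the independence complex of a path on four vertices is contractible.
\end{proof}

\subsection{Vector bundles}

We detect a stably free module by its underlying topological bundle, a method that goes back to Swan \cite{Swan}.

\begin{theorem}\label{thm:bundle}
Some open Richardson variety of \(\mathrm{SL}_{44}\) carries an algebraic vector bundle \(\mathcal F\) of rank two such that \(\mathcal F\oplus\mathcal O\cong\mathcal O^3\) and \(\mathcal F\) is topologically nontrivial.
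\end{theorem}

\begin{proof}
Let \(\Gamma\) have the two edges \(\{1,2\}\) and \(\{3,4\}\). Then \(N=44\), and \(Z_\Gamma=(\CC^2\setminus\{0\})^2\) deformation retracts onto \(M=S^3\times S^3\). For \(\nu\in\{0,1\}\), consider the morphism
\[
 \phi_\nu\colon Z_\Gamma\longrightarrow\CC^3\setminus\{0\},\qquad
 x\longmapsto(x_1x_3,\ x_2x_3^\nu,\ x_4).
\]
Let \(\mathcal E\) be the kernel of the tautological surjection \(\mathcal O^3\to\mathcal O\) on \(\CC^3\setminus\{0\}\). The bundle \(\mathcal F_\nu=\pi^*\phi_\nu^*\mathcal E\) is algebraic. It satisfies \(\mathcal F_\nu\oplus\mathcal O\cong\mathcal O^3\), because \(\Ri_{v,w}\) is affine. Since \(s^*\mathcal F_\nu\cong\phi_\nu^*\mathcal E\), it suffices to show that \(\phi_\nu^*\mathcal E\) is nontrivial on \(M\) for one value of \(\nu\).

Normalize \(\phi_\nu\) to a map \(M\to S^5\). For both values of \(\nu\), the point \((1,0,0)\) is a regular value, and its preimage is the circle
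\[
 x_2=x_4=0,\qquad x_1x_3=1.
\]
The framing is given by the normal coordinates \(\arg(x_1x_3)\), \(x_2x_3^\nu\), and \(x_4\). As \(x_3\) winds once along the circle, the two framings differ by the generator of \(\pi_1(\mathrm{SO}(5))\).

The circle can be isotoped into a ball of \(M\). By the Pontryagin construction, \(\phi_\nu\) is therefore homotopic to \(\psi_\nu\circ q\), where \(q\colon M\to S^6\) collapses \(S^3\vee S^3\), and where \(\psi_0,\psi_1\) are the two distinct elements of \(\pi_6(S^5)\cong\ZZ/2\). Choose \(\nu\) with \(\psi_\nu\neq0\).

On \(S^5\), the bundle \(\mathcal E\) is associated with the fibration \(\mathrm{SU}(2)\to\mathrm{SU}(3)\to S^5\). Hence \(\psi_\nu^*\mathcal E\) is classified by the image of \(\psi_\nu\) under the boundary map
\[
 \pi_6(S^5)\longrightarrow\pi_5(\mathrm{SU}(2))\cong\ZZ/2.
\]
This map is surjective because \(\pi_5(\mathrm{SU}(3))\cong\ZZ\) has no torsion. So \(\psi_\nu^*\mathcal E\) is a nonzero element of \(\pi_6(B\mathrm U(2))\cong\pi_5(\mathrm{SU}(2))\).

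Finally, consider the cofiber sequence
\[
 M\xrightarrow{\ q\ }S^6\longrightarrow\Sigma(S^3\vee S^3).
\]
Its second map is the suspension of a Whitehead product, and is thus null-homotopic. Hence \(q^*\colon\pi_6(B\mathrm U(2))\to[M,B\mathrm U(2)]\) sends no nonzero element to the trivial class. Therefore \(\phi_\nu^*\mathcal E\) is nontrivial on \(M\).
\end{proof}

\end{document}
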